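\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\sD}{\mathscr D}
\newcommand{\sV}{\mathscr V}
\newcommand{\st}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\par\smallskip{\it Proof.} }

\title{Smooth Isometric Embeddings in the Janet Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all sufficiently large $n$, every closed smooth Riemannian $n$-manifold admits a $C^\infty$ isometric embedding into $\R^{n(n+1)/2}$. This dimension is optimal. Strictly short maps can be uniformly approximated by such embeddings, and $\delta$-approximated by isometric immersions with curvature $O(1/\delta)$.
\end{abstract}
\tableofcontents

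\section{The Janet Dimension}

A smooth map $f$ from a Riemannian $n$-manifold $(X,g)$ to $\R^N$ is {\it isometric} if $df\cdot df=g$, and {\it strictly short} if $g-df\cdot df$ is positive definite. The first condition is a system of
$$s_n=\frac{n(n+1)}2$$
equations. For an isometric $f$, let $curv(f)$ be the supremum of the Euclidean curvatures of the images of geodesics.

\st{1.A. Embedding and Approximation Theorem.} {\sf There is an $n_0$ with the following property. Let $X$ be a closed $C^\infty$ Riemannian manifold of dimension $n\ge n_0$, let $N\ge s_n$, and let $f_0:X\to\R^N$ be a smooth strictly short map, for instance a constant one. Then, for every $0<\delta\le1$, there are

(a) a $C^\infty$ isometric embedding $X\to\R^N$ within distance $\delta$ of $f_0$;

(b) a $C^\infty$ isometric immersion $f_\delta$ within distance $\delta$ of $f_0$ such that
$$curv(f_\delta)\le C/\delta,\qquad C=C(X,g,f_0).$$}

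By doubling, compact manifolds with boundary also embed isometrically in $\R^{s_n}$. We prove the theorem for $N=s_n$. For larger $N$, keep the last $N-s_n$ coordinates of $f_0$ and subtract their metric from $g$.

\st{1.B. Sharpness.} The $j$-jet of $df\cdot df$ is a polynomial function of the $(j+1)$-jet of $f$, and $(s_n-1)\binom{n+j+1}{n}<s_n\binom{n+j}{n}$ for large $j$. So every $n$-manifold has metrics with no smooth isometric immersion into $\R^{s_n-1}$, even locally [G-R 1970]. Hence

\smallskip{\it for $n\ge n_0$ the optimal dimension in Nash's theorem for compact manifolds is exactly $n(n+1)/2$.}

\st{1.C. Earlier Results.} Nash's dimension for compact manifolds was $n(3n+11)/2$ [N 1956]. It was lowered to $s_n+2n+3$ by Gromov [Gr 1986] and to $\max(s_n+2n,\,s_n+n+5)$ by G\"unther [G\"u 1990]. The latter is the best bound we know of for general $n$. These proofs use free maps, which do not exist below dimension $s_n+n$. Closed surfaces were recently shown to immerse isometrically in $\R^4$ [OA 2026a].

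Locally, analytic metrics embed in $\R^{s_n}$ by the Janet--Cartan theorem [J 1926], [C 1927]. For smooth metrics the local statement fails when $n=2$ [OA 2026b]. It holds when $n=4$ [L 2026], and the local problem for $n\ge5$ is treated in [Y-W 2026], which we cite after [L 2026].

Conjecture 3.A of [Gr 2022] predicts $\delta$-approximation with curvature of order $1/\delta$ for $N\ge s_n+1$. Theorem 1.A proves this for Euclidean targets and large $n$, with one dimension to spare. It does not give the conjectured value of the constant $C$, and we have not computed $n_0$.

\st{1.D. Remarks on the Proof.} For $N=s_n$ the linearized equation is a square system, whose characteristic variety has singular points [B-G-Y 1983], [H-K 2012]. We show that at certain singular points this system has localized approximate solutions (Section 2). Their quadratic interaction corrects any small error in the metric (Section 3). We then build a family of flat models which have such points everywhere except at isolated places (Sections 4 and 5), and lay these models at a small scale over an approximately isometric map (Section 6).

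Several ideas are borrowed. The last step is a version of the compression argument of [Gr 2022]. Correcting a metric by small oscillations of increasing accuracy, without inverting the linearization, comes from [OA 2026a], as does the use of widely separated frequencies. Gaussian approximate solutions go back to [H 1960]. Positive solutions of the Gauss equation with prescribed support, as in 4.C, were constructed for other supports in [L 2026] and [Y-W 2026].

\st{1.E. Conventions.} We write $a\odot b$, or $ab$, for the symmetric product of covectors, and $\nabla^sv$ for the symmetrized derivative of a $1$-form. The $C^j$-norm is $\|\cdot\|_j$.

We constantly use the following form of general position. Let $z$ run over a subset of a $d$-manifold. Let $\mathcal B_z$ be a set of values of a finite-dimensional parameter $p$, defined by a fixed semialgebraic condition on $p$ and on finitely many smooth functions of $z$. {\it If all $\mathcal B_z$ have codimension $>d$, then almost every $p$ lies in no $\mathcal B_z$.} Indeed, by cell decomposition their union is covered by countably many Lipschitz images of sets of smaller dimension than the parameter space. ``Generic'' means ``almost every'' in a finite-dimensional family that realizes all jets of the order in question.

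\section{Gaussian Covectors and Good Fields}

A {\it field} on an $n$-manifold is a subbundle $W\subset S^2T^*$ of corank $n$. The example to keep in mind is the span of the second fundamental forms of an immersion into $\R^{s_n}$. Choose maps $\pi_x:S^2T_x^*\to\R^n$ with kernels $W_x$ and put
$$\sigma(x,\xi)v=\pi_x(\xi\odot v),\qquad \xi,v\in T_x^*.$$
Elements of $W_x^\perp$ are regarded both as linear forms on $\R^n$ and as symmetric bilinear forms on $T_x^*$.

\st{2.A. Definitions.} Suppose that $\sigma(y,\xi)$ has corank two. Let $v_1,v_2$ span its kernel, and let $c_1,c_2\in W_y^\perp$ span the forms with $c(\xi,\cdot)=0$. Assume that the four linear forms $c_i(\cdot,v_a)$ are independent. Then the corank two covectors near $\xi$ form an analytic submanifold $\Sigma\subset T_y^*$ of codimension four, whose tangent space is the common kernel of these forms. Put
$$q(\xi,\xi')=\det\big(c_i(\xi',v_a)\big).$$

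On functions of $z\in\R^n$ consider the operators
$$\sigma_1=\partial_x\sigma(y,\xi)z+\sigma(y,-i\partial_z),\qquad \mathsf M=(c_i\sigma_1v_a)_{i,a=1,2}.$$
The entries of $\mathsf M$ are self-adjoint. Their commutators are scalars, given by Poisson brackets, and depend only on the $1$-jet of $W$.

We call $\xi$ {\it Gaussian} if there is an $\e\in\C v_1+\C v_2$ such that the operators $a_i=c_i\sigma_1\e$ commute and the Hermitian matrix $H=([a_i,a_j^*])$ is positive definite and not real. Then $\e$ and $\bar\e$ are independent. After a real change of $c_1,c_2$,
$$H=\begin{pmatrix}1&i\tau\\-i\tau&1\end{pmatrix},\qquad 0<\tau<1.$$
Replacing $\e$ by $\e+t\bar\e$ turns $[a_1,a_2]$ into $2i\tau t+O(t^2)$. So $[\e]$ is a simple root of a quadratic equation, the other root being $[\bar\e]$. It follows that being Gaussian is an open condition on $\Sigma$ and on the jet of $W$, and that $\tau$ is an analytic function.

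\st{2.B. Oscillator Lemma.} {\sf If $\tau$ is Diophantine, then $\mathsf M$ has a continuous right inverse on the Schwartz space, and $\mathsf M(\Omega\e)=0$ for a nonzero Schwartz function $\Omega$. For fixed $\tau$, the inverse is locally uniformly bounded and $\Omega$ depends smoothly on the data.}

\pf Put $b_\pm=(a_1\pm ia_2)/\sqrt2$. Then $[b_\pm,b_\pm^*]=1\pm\tau$ and $[b_+,b_-]=[b_+,b_-^*]=0$. By a metaplectic transformation, which can be chosen locally smoothly in the data, the $b_\pm$ become multiples of the standard annihilation operators in $z_1,z_2$. Let $\Omega$ correspond to the standard Gaussian.

The equation $\mathsf M(F\e+G\bar\e)=h$ reads
$$b_+F+b_-^*G=h_+,\qquad b_-F+b_+^*G=h_-.$$
The operator $b_+b_+^*-b_-b_-^*$ has eigenvalues $(k-l)+\tau(k+l+2)$, $k,l\ge0$, on Hermite functions, so it is invertible on the Schwartz space. Solve
$$(b_+b_+^*-b_-b_-^*)G=b_+h_--b_-h_+.$$
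Then $h'_\pm=h_\pm-b_\mp^*G$ satisfy $b_-h'_+=b_+h'_-$. The function
$$F=(b_+^*b_++b_-^*b_-)^{-1}(b_+^*h'_++b_-^*h'_-),$$
with the inverse taken off the ground state, satisfies $b_\pm F=h'_\pm$. QED.

\st{2.C. Definition.} A field is {\it good} at $y$ if there are Gaussian covectors $\xi_1,\dots,\xi_A$, called {\it witnesses}, such that

$\bullet_1$ the vectors $\pi(\xi_a^2)$ positively span $\R^n$;

$\bullet_2$ the function $\tau$ is not constant on the germ of $\Sigma$ at any $\xi_a$;

$\bullet_3$ the function $q$ is not identically zero on the germ of $\Sigma\times\Sigma$ at any $(\xi_a,\xi_b)$, including $a=b$.

One may take $A\le2n$, so this is a semialgebraic condition on the $1$-jet of $W$. By analyticity it is open, and witnesses remain witnesses when moved slightly in $\Sigma$.

\st{2.D. Example.} {\sf For $m_1=40$ there is a cubic polynomial map $\Psi_0:\R^{m_1}\to\R^{s_{m_1}-m_1}$ whose Hessians span a good field near the origin.}

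\pf Mark twelve basis covectors $\xi_l,\xi_l',v_{la},v'_{la}$, where $l,a\in\{1,2\}$, and let $V'$ be the span of the other $28$. Take $\pi$ generic subject to
$$\pi(\xi_lv_{la})=0,\qquad \pi(\xi_l'v_{la}+\xi_lv'_{la})=0,\qquad \pi(\xi_1^2+\xi_2^2)=0.$$
The conditions that follow are Zariski open, so they may be checked one at a time.

For each $l$, the map $\pi(\xi_l\odot\cdot)$ is arbitrary modulo $v_{l1},v_{l2}$. Hence these two covectors span its kernel. Once this map is fixed, $\pi$ is still arbitrary on $v_{la}\odot V'$, on $S^2V'$, on $\xi_l'v'_{la}$ and on $\xi_{3-l}v_{la}$. Therefore the forms $c_i(\cdot,v_{la})$ are independent, $c_1$ has rank at least three, $\det(c_i(\xi_l',v'_{la}))\ne0$, and $q(\xi_l,\xi_{3-l})\neq0$. The covector $\xi_l'$ is tangent to $\Sigma$ at $\xi_l$. Along a curve $\xi(t)$ in $\Sigma$ with this velocity, differentiating the kernel equation twice gives
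$$c_i(\xi(t),v_{la})=-t^2c_i(\xi_l',v'_{la})+O(t^3).$$
This proves $\bullet_3$.

We can make both tangent spaces $T_{\xi_l}\Sigma$ contain a fixed $24$-dimensional subspace of $V'$, without restricting $\pi(\xi_l\odot\cdot)$. Thus the two spaces $\pi(\xi_l\odot T_{\xi_l}\Sigma)$ together span $\R^{40}$. Suppose that $c\in W^\perp$ is nonnegative on $\Sigma$ near $\xi_1$ and $\xi_2$. Since $c(\xi_1^2+\xi_2^2)=0$, it has a local minimum at both points. It then annihilates both spaces, so $c=0$. Hence finitely many points of $\Sigma$, arbitrarily near $\xi_1,\xi_2$, satisfy $\bullet_1$.

Let $\Psi_0$ have components $\frac12w+\frac16T(w)$, where $w$ runs over a basis of $\ker\pi$ and $T$ is a linear map from $\ker\pi$ to cubic forms. At a point $\xi\in\Sigma$,
$$c_i\sigma_1v_a=c_i(-i\partial_z,v_a)-\langle c_i,T(\xi v_a)(z,\cdot,\cdot)\rangle.$$
Since $c_1$ is an irreducible quadric, the eight cubics $c_i\cdot c_j(\cdot,v_b)$ are independent. So all commutators of the entries of $\mathsf M$ can be prescribed by choosing the two cubic forms $T(\xi v_a)$. Use this to make $\xi_1$ and $\xi_2$ Gaussian. For a nearby $\xi\in\Sigma$ not parallel to $\xi_l$, the four tensors $\xi v_a$, $\xi_lv_{la}$ are independent. A small change of $T$ therefore makes $\tau(\xi)\ne\tau(\xi_l)$, which gives $\bullet_2$. QED.

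\medskip
Goodness passes from a few variables to many. Let $\varphi$ be a submersion to an $m$-manifold carrying a good field $W_0$. Suppose that $W$ contains $\varphi^*W_0$ to first order at $y$. Write $T_y^*=V\oplus V^c$, where $V$ is the image of $\varphi^*$. For $\xi\in V$ there is a natural map of $n$-dimensional spaces
$$\Delta(\xi):(S^2V/W_0)\oplus(\xi\odot V^c)\to S^2T_y^*/W_y.$$
We say that $W_0$ is {\it attached} to $W$ if it has witnesses at all of which $\Delta$ is invertible.

\st{2.E. Inheritance Lemma.} {\sf If $W_0$ is attached to $W$, then $W$ is good at $y$, with witnesses arbitrarily close to those of $W_0$.}

\pf Use coordinates $(x',x'')$ with $\varphi=x'$, and take $V^c$ spanned by $dx''$. At a witness $\xi$, use $\Delta(\xi)^{-1}$ to define $\pi_x$. Then $\pi_x$ restricts to $(\pi_0(x'),0)$ on $S^2V$, and $\sigma(y,\xi)=\sigma_0(y',\xi)\oplus Id$. The kernel and cokernel are thus those of $W_0$. The entries of $\mathsf M$ differ from those for $W_0$ only by constant combinations of the $\partial/\partial z''$, which do not affect commutators. So $\xi$ is Gaussian. Near $\xi$ the manifold $\Sigma$ contains $\Sigma_0$, with the same $\tau$ and $q$ there, and $T_\xi\Sigma+V=T_y^*$. This gives $\bullet_2$ and $\bullet_3$.

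Let $c\in W_y^\perp$ be nonnegative on $\Sigma$ near all the witnesses. By $\bullet_1$ for $W_0$, it vanishes on $S^2V$. So it has a local minimum on $\Sigma$ at each witness $\xi$, and $c(\xi,\cdot)$ vanishes on $T_\xi\Sigma+V=T_y^*$. Thus $c\circ\Delta(\xi)=0$ and $c=0$. Hence finitely many nearby points satisfy $\bullet_1$. QED.

\st{2.F. Attachment Lemma.} {\sf Let $V_1,\dots,V_B\subset T^*$ be independent $m$-dimensional subspaces with sum $V$, each carrying the $1$-jet of a good field $W_b\subset S^2V_b$. Let $W_f\supset\bigoplus W_b$ satisfy
$$\dim\big(W_f\cap(V\odot T^*)\big)\le e+\sum\dim W_b.$$
If $n$ is large compared with $B$ and $m$, then among the subspaces $W\supset W_f$ of codimension $n$, those to which no $W_b$ is attached have codimension at least $(B/5-e)n$.}

\pf Write $W=\ker\pi$ and $T^*=V\oplus V'$. Only the restriction of $\pi$ to $(V\odot T^*)/\bigoplus W_b$ matters. The condition $\pi(W_f)=0$ imposes at most $en$ linear equations on it. So it suffices to prove the bound $Bn/5$ for an arbitrary restriction.

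Fix witnesses for each $W_b$. If $W_b$ is not attached, then $\Delta$ is singular on the whole germ of $\Sigma$ at one of them. There are finitely many choices, so we fix this witness and an analytic arc $\xi_b(t)=e_0+te_1+O(t^2)$ in its germ, with $e_0,e_1$ independent.

The kernel of $\pi$ on $S^2V/\bigoplus W_b$ has dimension $\ge B/4$ only in codimension $\ge Bn/5$. Fix $\pi$ on this space with a smaller kernel. Each basis vector of the space, adapted to the blocks, involves at most two of the $V_b$. Hence at most $B/2$ indices $b$ have a nonzero kernel vector in $(V_b\odot V)/W_b$.

For any other $b$, the matrix of $\Delta(\xi_b(t))$ has the form
$$\Big[\,F(t)\ \Big|\ \sum_i\xi_{b,i}(t)M_i\,\Big].$$
Here $F(t)$ is fixed, $F(0)$ has rank $Bm$, and the $M_i:V'\to\R^n$ are the components of $\pi$ on $V_b\odot V'$. The identical vanishing of its determinant defines a complex algebraic cone in the $M_i$. Replace $t$ by $\varepsilon t$ and $M_1$ by $M_1/\varepsilon$, and let $\varepsilon\to0$. The limit condition says that the square pencil $M_0+tM_1$, of size $n-Bm$ modulo the image of $F(0)$, is singular. This has codimension $n-Bm+1$ [W 1984]. A complex linear subspace of that dimension which meets the limit cone only at $0$ does the same for small $\varepsilon$. So the original cone has at least this codimension.

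The conditions for different $b$ involve different variables, and there are at least $B/2$ of them. QED.

\st{2.G. Switching Lemma.} {\sf Let $E_\iota$ be finitely many vector spaces and let $P_x:\bigoplus E_\iota\to T_x^*$ depend continuously on a point of a closed manifold. Suppose that the kernel of $P_x$ on any four summands has dimension at most one. Then there are open sets $O_\iota$, no point lying in more than two of their closures, such that $P_x$ is injective on $E_\iota+E_{\iota'}$ whenever $x\notin O_\iota\cup O_{\iota'}$.}

\pf At each point there is at most one kernel line involving at most two summands. So the compact sets where $P_x$ is not injective on a single $E_\iota$ are disjoint. Give them neighbourhoods $N_\iota$ with disjoint closures. The sets where $P_x$ is not injective on $E_\iota\oplus E_{\iota'}$, with $N_\iota\cup N_{\iota'}$ removed, are again compact and disjoint. Give these neighbourhoods with disjoint closures too, and add each one to $N_\iota$ or to $N_{\iota'}$. QED.

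\smallskip
We combine this with a simple observation.

\smallskip\noindent
$(*)$ {\it If $Q\in S^2Y$ has rank at least three and $P:Y\to T^*$ sends $Q$ to zero, then $\dim\ker P\ge2$.}
\smallskip

Indeed, we may assume $Q$ nondegenerate, and the image of the transpose of $P$ is isotropic for $Q$.

\st{2.H. Torus Corollary.} {\sf For some $m_0$ there is a trigonometric polynomial map $\Theta:\T^{m_0}\to\R^{N_0}$, $N_0=s_{m_0}-m_0$, whose Hessians span a field that is good everywhere.}

\pf Put $e=3s_{m_1}$ and $B=5e+10$, and let $m_0$ be large. Take $B+3$ generic maps $\varphi_b$ from $\T^{m_0}$ to the neighbourhood of the origin in 2.D. At each point their differentials, taken together, have corank at most one. The Hessians of their components are independent modulo $V\odot T^*$, where $V$ is the span of these differentials.

Apply 2.G, and choose smooth $\epsilon_b\ge0$ positive exactly on $O_b$ and flat elsewhere. Let $\Theta$ consist of the $\varphi_b$, the maps $\Psi_0\circ\varphi_b+\epsilon_b\vartheta_b$, and further components $\vartheta$, with $\vartheta_b$ and $\vartheta$ generic.

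At a given point let $W_f$ be spanned by the Hessians of all $\varphi_b$ and of those $\Psi_0\circ\varphi_b$ for which $\epsilon_b=0$. These Hessians are independent by 2.G and $(*)$. At least $B+1$ of the $\epsilon_b$ vanish, and $B$ of the corresponding $d\varphi_b$ are independent. For these $b$, the span of the Hessians of $\Theta$ contains the pullback of the field of 2.D to first order. The hypothesis of 2.F holds with the above $e$.

The remaining Hessians are arbitrary. They are dependent modulo $W_f$ in codimension $m_0+1$, and attachment fails in codimension $\ge2m_0$. So a generic $\Theta$ is good everywhere by 2.E. By openness we may replace it by a trigonometric polynomial. QED.

\section{Correction of Small Errors}

We consider operators on sections $U$ of a vector bundle of rank $s_n$, with values in $S^2T^*$, of the form
\begin{equation}\label{op}
\sD(U)=h_0+\nabla^s(\alpha U)+\beta U+d(\cE U)\cdot d(\cE U).
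\end{equation}
Here $\alpha,\beta,\cE$ are bundle maps to $T^*$, $S^2T^*$ and a Euclidean space. The {\it recentred} operator $u\mapsto\sD(U+u)-\sD(U)$ has the same form, with coefficients
$$\alpha+2\,d(\cE U)\cdot\cE,\qquad \beta-2\nabla^2(\cE U)\cdot\cE,\qquad\cE.$$

The operator is {\it regular} at a point if $\alpha$ is onto and $\beta$ is injective on $\ker\alpha$. Then $W=\beta(\ker\alpha)$ is a field, and $\beta^{-1}:W\to\ker\alpha$ is defined. The operator is {\it good} if, moreover, $W$ is good with witnesses satisfying $\cE\beta^{-1}(\xi_a\odot\e)\ne0$. This is an open condition on its {\it jet} $(j^1\alpha,j^1\beta,\cE)$. Regularity and goodness {\it at $U$} refer to the recentred operator.

\st{3.A. Correction Theorem.} {\sf Let $X_i$ be closed $n$-manifolds of uniformly bounded geometry. Let $\sD_i$ be operators (\ref{op}) on them, with $h_0=0$ and with coefficients bounded in $C^\infty$. Let $h_i\to0$ in $C^\infty$, and suppose that the jets of $\sD_i$ along the supports of $h_i$ lie in a fixed compact set of good jets. Then, for large $i$, there are smooth $u_i\to0$ in $C^\infty$ with $\sD_i(u_i)=h_i$.}

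\smallskip
Cover the supports by small balls of a fixed radius, and split these into boundedly many families with disjoint doubles. Decompose $h_i$ accordingly and treat one family at a time, recentring after each. It thus suffices to work on a ball where the jets are close to one good jet, and to find $u_i$ supported in its double.

Move the witnesses of this jet so that $d\tau\ne0$ on $\Sigma$ at each of them, the values of $\tau$ are Diophantine, and $q(\xi_a,\xi_b)\ne0$ for $a\ne b$. By the implicit function theorem they extend, with these values of $\tau$, to smooth functions of the jet. So we have covector fields $\xi_a(x)$. Write
$$\sD(u)=Lu+Q(u,u),\qquad Q(u,u')=d(\cE u)\cdot d(\cE u').$$

\st{3.B. Modes.} In 3.B--3.D everything depends on a parameter $\mu\to\infty$, and $\Lambda=\mu^{40}$. The coefficients are bounded in $C^4$, and their derivatives of order $j\ge4$ are $O(\mu^{2(j-4)})$. A term is {\it negligible} if it is $O(\Lambda^{-M'})$ in $C^0$, where $M'$ is fixed in advance and as large as we wish. All the constructions below enlarge supports by $O(\mu^{-2})$.

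Let $t\in\mathbb Z^A$ with $|t|\le\Lambda^{o(1)}$, and put $t\cdot\xi=\sum t_a\xi_a$. Let $\cA_t$ be the class of sections that remain bounded by $\Lambda^{o(1)}$ after applying any fixed product of the operators
$$\Lambda^{-1/2}\big(\partial_j-i\Lambda\,(t\cdot\xi)_j\big).$$
Bounds for families of such {\it modes} are understood to be uniform. We have $\cA_t\cA_{t'}\subset\cA_{t+t'}$ and $Q(\cA_t,\cA_{t'})\subset\Lambda^2\cA_{t+t'}$. By interpolation, an element of $\cA_0$ which is $O(\Lambda^{-1/4})$ lies in $\Lambda^{-1/4}\cA_0$.

Call $t\ne0$ {\it admissible} if any two of its nonzero entries differ in absolute value by a factor of at least $R_0$, a large constant.

\st{3.C. Linear Lemma.} {\sf If $t$ is admissible and $h\in\cA_t$, then $Lu-h$ is negligible for some $u\in\Lambda\cA_t$.}

\pf Split $u$ into $v=\alpha u$ and $w\in\ker\alpha$. The equation $Lu=h$ is equivalent to $Pv=\pi h$, where $P$ is a real first order system with symbol $\sigma$. The component $w$ is then found algebraically from $h$ and $j^1v$.

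Suppose that $t$ has at least two nonzero entries, the largest being $t_a$ and the next $t_b$. Up to a nonzero factor,
$$\det\sigma(\xi_a+\varepsilon\xi_b+o(\varepsilon))=\varepsilon^2q(\xi_a,\xi_b)+o(\varepsilon^2).$$
So $\sigma(x,t\cdot\xi)^{-1}\in\cA_0$ if $R_0$ is large. On $\cA_t$ we have $P=i\Lambda\sigma(x,t\cdot\xi)+O(\Lambda^{1/2})$, and a finite Neumann series solves the equation.

Now let $t_a$ be the only nonzero entry. By complex conjugation we may assume $t_a>0$. Put $\lambda=\Lambda t_a$, $\hbar=\lambda^{-1/2}$ and $z=(x-y)/\hbar$. Then
$$P\big(e^{i\lambda\xi_a(y)(x-y)}F(z)\big)=i\lambda\,e^{i\lambda\xi_a(y)(x-y)}(\sigma_0+\hbar\sigma_1+\hbar^2R)F.$$
Here $\sigma_0=\sigma(y,\xi_a(y))$. After extending the coefficients beyond the ball, $R$ is uniformly continuous on the Schwartz space. Let $\sigma_0^+$ be a right inverse of $\sigma_0$ on its image. Let $\mathsf B_1$ be the map $(c_1,c_2)$ followed by the right inverse of $\mathsf M$ from 2.B; it takes values in $\ker\sigma_0$. Then
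$$\mathsf B=\hbar^{-1}\mathsf B_1+\sigma_0^+(1-\sigma_1\mathsf B_1)$$
satisfies $(\sigma_0+\hbar\sigma_1+\hbar^2R)\mathsf B=1+O(\hbar)$. Iteration gives a right inverse of size $O(\hbar^{-1})$, to any finite accuracy.

Decompose $\pi h$ by a partition of unity at scale $\hbar$, with centres $y$. The pieces have the above form, with Schwartz seminorms $\Lambda^{o(1)}$. Solve for each piece, cut off at distance $\Lambda^{-1/4}$ from $y$, and sum. Since $\xi_a$ is Lipschitz, the sum $v$ lies in $\Lambda^{-1/2}\cA_t$. Hence $w\in\Lambda^{1/2}\cA_t$. QED.

\smallskip
The same inverse corrects $\Omega\e-\hbar\sigma_0^+\sigma_1\Omega\e$ to an approximate null solution $F=\Omega\e+O(\hbar)$. Multiply the corresponding $v$ by $\lambda^{-2}$ and a normalizing constant, and recover $w$. We get a {\it packet} $u_{y,\lambda}$ of size $\lambda^{-1}$, with $Lu_{y,\lambda}$ negligible and
\begin{equation}\label{packet}
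2Q(u_{y,\lambda},\bar u_{y,\lambda})=G_y\big(\lambda^{1/2}(x-y)\big)\,\xi_a(y)^2+O(\hbar).
\end{equation}
Here $G_y$ is the multiple of $|\Omega|^2$ with integral one, and the remainder is measured in the Schwartz space. The normalization is possible because $\cE\beta^{-1}(\xi_a\odot\e)\neq0$.

\st{3.D. Quadratic Lemma.} {\sf Let $h\in\cA_0$ be real, let $l_0$ be a fixed integer, and let $T_0\le\Lambda^{o(1)}$. There are a real $w\in\cA_0$ and $\Lambda^{o(1)}$ modes $u_\kappa\in\Lambda^{-1}\cA_{t_\kappa}$, with $Lu_\kappa$ negligible, such that
$$h-Lw-2\sum_\kappa Q(u_\kappa,\bar u_\kappa)\in\Lambda^{-1/4}\cA_0.$$
Moreover, if $|t|\le T_0$ and $t$ is zero or admissible, then $t+\sum n_\kappa t_\kappa$ is admissible whenever $0<\sum|n_\kappa|\le l_0$.}

\pf The term $Lw$, with $w\in\ker\alpha$, absorbs any section of $W$. So we work modulo $W$, and by interpolation only the $C^0$-norm of the error has to be estimated. By $\bullet_1$,
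$$\pi h=\sum h_a\pi(\xi_a^2),\qquad \sum k_a\pi(\xi_a^2)=0,$$
where $h_a\in\cA_0$ and the $k_a$ are smooth positive functions.

Fix a small $\varkappa>0$, an integer $I\approx\Lambda^\varkappa$ and an integer $J\ge2/\varkappa$. We treat $a=1,\dots,A$ in turn. Let $N_a$ be an integer equal to about $10R_0l_0$ times the largest of $T_0$ and the frequencies already chosen. Put $T=N_aI^{2nl_0+4}$ and $\varpi=(\Lambda T)^{-1/2}$.

{\it Frequencies.} We place $J+1$ packets at each point of the lattice $\varpi I^{-1}\mathbb Z^n$, and cut them off at distance $I\varpi$. The {\it colour} $\kappa$ of a packet consists of its number $j\in\{0,\dots,J\}$ and of its lattice coordinates modulo $3I^2$. Packets of one colour have disjoint supports. Give each colour a multiple $T_\kappa$ of $N_a$ with
$$|T_\kappa/T-1-j/I|\le I^{-2},$$
in such a way that the $T_\kappa$ satisfy no integer relation of length $\le l_0$. A greedy choice works, since there are about $I^{2nl_0+2}$ candidates and $O(I^{2nl_0})$ forbidden values. Let $t_\kappa$ have the single nonzero entry $T_\kappa$, in place $a$, and use $\lambda=\Lambda T_\kappa$ for the packets of this colour. The choice of the $N_a$ gives the assertion on admissibility.

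{\it Equalizing the widths.} In the variable $z=(x-y)/\varpi$, a suitably normalized packet contributes
$$G_{y,s}(z)=s^{n/2}G_y(s^{1/2}z),\qquad s=T_\kappa/T.$$
Let $\bar G_y$ be the average of $G_{y,s}$ over $s=1+j/I$, $0\le j\le J$. Apply Lagrange interpolation in $s$ at the $J+1$ actual nodes $T_\kappa/T$ belonging to $y$. It gives weights $\omega_\kappa=(J+1)^{-1}+O(I^{-1})>0$ such that
$$\sum_j\omega_\kappa G_{y,T_\kappa/T}=\bar G_y+O(I^{-J-1})$$
in the Schwartz space.

{\it Amplitudes.} Invert the Taylor series of the convolution with $\bar G_y$ to order $J$. This gives
$$\tilde h_a=\sum_{|\gamma|\le J}m_\gamma(y)\varpi^{|\gamma|}\partial^\gamma h_a,$$
with Lipschitz coefficients $m_\gamma$, such that
$$\int\tilde h_a(x-\varpi z)\bar G_x(z)\,dz=h_a(x)+O\big(\Lambda^{o(1)}(\varpi+T^{-J/2})\big).$$
Let $\chi\ge0$ be a cutoff at scale $\mu^{-2}$, equal to one on the support of $h$. Since $\varpi\partial$ gains $T^{-1/2}$ on $\cA_0$, there is a number $K_0\le\Lambda^{o(1)}$, independent of $a$, such that
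$$f_a=\tilde h_a+K_0\chi k_a\ge0.$$
Let $u_\kappa$ be the sum of the packets of colour $\kappa$, with amplitudes $(I^{-n}\omega_\kappa f_a(y))^{1/2}$.

Use (\ref{packet}), and replace $\bar G_y$ and $\xi_a(y)$ by their values at $x$. By Poisson summation, the lattice sum equals the corresponding integral up to $O(I^{-\infty})$. For small $\varkappa$ we obtain
$$2\sum_\kappa Q(u_\kappa,\bar u_\kappa)=\sum_a(h_a+K_0\chi k_a)\xi_a^2+O(\Lambda^{-1/3}).$$
The main term equals $h$ modulo $W$.

Each seminorm of $\Lambda u_\kappa$, the frequencies and the number of colours are bounded by $\Lambda^{C\varkappa+o(1)}$, with $C$ independent of $\varkappa$. Finally let $\varkappa\to0$ sufficiently slowly. QED.

\st{3.E. One Step.} {\sf Let $p\ge20$ and $j_0$ be integers, and put $M=80(p+1)$ and $K=K_p=40M+3$. Let $\sD$ be bounded in $C^4$, with jets close to the chosen good jet. If $\mu$ is sufficiently large and
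$$\|\sD\|_K\le\mu^K,\qquad\|h\|_K\le\mu^K,\qquad\|h\|_0\le\Lambda^{-p},$$
then there is a smooth $u$, supported within $1/\mu$ of the support of $h$, such that
$$\|u\|_j\le\Lambda^{j+1-p/2}\quad(j\le j_0),\qquad\|\sD(u)-h\|_0\le\Lambda^{-M}.$$}

\pf It suffices to treat an arbitrary sequence of data with $\mu\to\infty$. Mollify $h$ and the coefficients at scale $\mu^{-2}$, using a compactly supported kernel whose moments of orders $1,\dots,K$ vanish. This changes $\sD(u)-h$ by $o(\Lambda^{-M})$ when $\|u\|_1\le1$. We are now in the setting of 3.B, with $h\in\Lambda^{-p}\cA_0$.

We use real sums of $\Lambda^{o(1)}$ modes, labelled by formal integer combinations of the frequencies introduced so far. A sum has {\it size} $\varepsilon$ if its modes lie in the classes $\varepsilon\cA_t$. The number of operations below is bounded in terms of $M$. So all labels have length at most some $l_0$ known in advance, and by 3.D all nonzero labels are admissible.

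Suppose that $u$ has size $\Lambda^{-p/2}$ and that $h-\sD(u)$ is, up to a negligible term, a zero mode of size $\varepsilon\le\Lambda^{-p}$. Initially $u=0$. Apply 3.D to this error divided by $\varepsilon$, and add
$$\varepsilon^{1/2}\sum(u_\kappa+\bar u_\kappa)+\varepsilon w$$
to $u$. Call a label {\it new} if it involves the $t_\kappa$, and {\it old} otherwise. With $\varrho=\Lambda^{-1/4}$, the error now has
\begin{equation}\label{sizes}
\text{new modes of size }\varrho\Lambda^{-5}\varepsilon^{1/2},\qquad\text{old modes of size }\varrho\varepsilon.
\end{equation}

Set its zero mode aside and cancel the other modes by 3.C. The correction has new modes of size $\varrho\Lambda^{-4}\varepsilon^{1/2}$ and old modes of size $\varrho\Lambda\varepsilon$. The whole of $u$ has size $\Lambda^{-10}$, and its new modes have size $\varepsilon^{1/2}$. A product of an old and a new mode is new. Hence the quadratic error created by the correction satisfies (\ref{sizes}) with $\varrho\Lambda^{-2}$ in place of $\varrho$.

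After boundedly many repetitions only a zero mode of size $\Lambda^{-1/4}\varepsilon$ is left, up to a negligible term. Repeat the whole procedure until $\varepsilon\le\Lambda^{-M-1}$. QED.

\st{3.F. Proof of 3.A.} Apply 3.E with $j_0=K_p+2$, recentre, replace $h$ by the remaining error, and replace $\mu$ by $\Lambda^2$. The new $\Lambda$ is the $80$th power of the old one, so the bound on $\|h\|_0$ is reproduced, even with $p+1$ in place of $p$. The $C^K$-bounds are reproduced because the coefficients are affine, and the error is quadratic, in the accumulated correction. The corrections are summably small in $C^6$, so the jets stay close to the good jet. The total enlargement of the support is small.

As $\mu$ grows, we may eventually take $j_0=K_{p+1}+2$. The finitely many earlier corrections are smooth, so after some further steps the hypotheses hold for $p+1$. Pass to $p+1$, and continue in this way. Each correction is at most $\Lambda^{-1}$ in $C^j$ for $j\le p/2-2$, and $p\to\infty$. So the series converges in $C^\infty$ to an exact solution.

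Since $h_i\to0$, the initial $p$ and $\mu$ can be taken to tend to infinity with $i$. This gives $u_i\to0$. QED.

\section{Phases and Quadratic Maps}

\st{4.A. Counting Lemma.} {\sf Let $Q$ be a quadratic form of rank $\ge\rho$ on $\R^l$. Let $\mathcal S\subset S^2T^*$ be a subspace of codimension $\ge(j+\rho)n$, and fix $a_i'\in T^*$ and $h\in S^2T^*$. Then the linear maps $P=(a_1,\dots,a_l):T\to\R^l$ with
$$P^*Q+\sum a_i\odot a_i'\in h+\mathcal S$$
form a set of codimension at least $\rho j/2$.}

\pf Diagonalize $Q$ and freeze all but $\rho$ of the $a_i$. We may then assume $l=\rho$ and $P^*Q=\sum\pm a_i^2$. Differentiate twice along a curve in a smooth stratum of the solution set. Every tangent vector satisfies
$$\sum\pm\dot a_i^2\in\mathcal S+V\odot T^*,\qquad V=\mathrm{span}(\pm2a_i+a_i').$$
The annihilator of the right side has dimension $\ge jn$. If a linear space of quadratic forms has maximal rank $r$, then all its elements vanish on the kernel of one of rank $r$, so its dimension is at most $rn$. The annihilator therefore contains a form $c$ of rank $\ge j$. The tangent space is isotropic for the form $\sum\pm c(\dot a_i,\dot a_i)$, which has rank $\ge\rho j$. QED.

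\medskip
{\it Constants.} Fix $\Theta$ and $m_0$ from 2.H, and put
$$d=10m_0,\quad e=3s_{m_0}+10(d+2),\quad B=5(e+8),\quad m''=2(B+5)(d+2).$$
Let $C_1$ be a sufficiently large integer, and then let $n$ be sufficiently large. Put
$$m=n-\lceil n/1000\rceil,\qquad m'=m-m'',\qquad k=s_n-s_m+C_1n+O(1),$$
with $k$ divisible by $d+2$. Note that $k\le n^2/500$.

On $\R^d$ fix $d+2$ integer linear forms, the {\it circle forms}, and $m_0$ integer combinations of them, the {\it block forms}, so that any $d$ of all these forms are independent. Take $k/(d+2)$ copies of $\R^d$, called {\it groups}. Block forms are used only in the first $B+3$ groups. An {\it item} $\iota$ is either one circle form or the set of block forms of one group, and $E_\iota$ is its span. Any four items have independent spans.

Let $Q=\sum Q_\iota$ with $Q_\iota\in S^2E_\iota$, and suppose that $l$ of the terms are nonzero. Then
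\begin{equation}\label{rank}
\mathrm{rank}\,Q\ge\min(l,3).
\end{equation}
Ranks add over groups, so it is enough to check this in one group. If at most $d-m_0$ circles occur, the spans of the items are independent. If $l'>d-m_0$ circles occur, the restriction of $Q$ to the common kernel of the block forms has rank $\ge l'-2(m_0+2)$. In either case, this restriction is nonzero as soon as one circle occurs.

A map $\Phi$ from $X$ to the sum of the groups gives functions $\phi_1,\dots,\phi_k$ on $X$, by composition with the circle forms. Choose one circle from each of the first $5n$ groups and call it {\it basic}. To each basic $j$ assign a trigonometric polynomial $\gamma_j:\T^1\to\R^{m'}$ of degree $n^3$.

\st{4.B. Phase Lemma.} {\sf For generic $\Phi$ and $\gamma$ there are open sets $O_\iota\subset X$, no point lying in more than two of their closures, such that the following hold at every $x$.

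(i) The map $\bigoplus_{x\notin O_\iota}S^2E_\iota\to S^2T_x^*$ induced by $d\Phi$ is injective.

(ii) The differentials of all the block forms satisfy at most one relation. If $V$ is their span, the $d\phi_j^2$ satisfy at most $10(d+2)$ independent relations modulo $V\odot T^*$.

(iii) Any $2n$ basic covectors $d\phi_j$ span $T_x^*$.

(iv) Let $P'=\sum_{basic}\zeta_j\gamma_j'(\theta_j)\otimes d\phi_j$, where the $\theta_j$ are arbitrary, $\zeta_j\in[0,1]$, and all but two $\zeta_j$ equal one. Then $P'^*S^2\R^{m'}$ and the $d\phi_j^2$, with any two omitted, span $S^2T_x^*$.}

\pf Statement (iii) and the first part of (ii) are ordinary general position. So is the fact that the forms of any five groups have differentials with at most one relation.

(i) Let $Q=\sum Q_\iota$ pull back to zero, and suppose that it involves $G$ groups. If $G\ge6$, apply 4.A with $\mathcal S=0$, $\rho=\min(G,\lfloor n/10\rfloor)$ and $j=\lfloor0.4n\rfloor$. The codimension $\rho j/2$ exceeds $n$ plus the number of parameters in $Q$, which is at most $\min(Gd^2,k+O(1))$. So $G\le5$. By (\ref{rank}) and $(*)$, the form $Q$ then involves at most two items. Now apply 2.G.

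(ii) Fix the differentials of the block forms and add the groups one at a time. Let $\mathcal S$ be the span of $V\odot T^*$ and the squares already added. By 4.A with $\rho=1$ and $j=\lfloor n/3\rfloor$, the squares of the next group are dependent modulo $\mathcal S$ only in codimension $\ge n/10$. This can happen for at most ten groups at one point.

(iv) The point $x$ and the variables $\theta_j,\zeta_j$ give fewer than $7n$ parameters. By (iii), $P'$ is a surjective linear function of $\gamma$. Since $n-m'\ge n/1000$, generically $P'$ has rank $\ge m'-7001$ everywhere. So $P'^*S^2\R^{m'}$ has codimension at most $s_n-s_m+(m''+7001)n$.

Discard the first $5n$ groups and those of the two omitted circles, and add the others one at a time. While the codimension of the span is at least $(2d+7)n$, the next group lowers it by $d+2$, outside a set of positive codimension, by 4.A. Afterwards the next group lowers it by at least one, again outside a set of positive codimension. At most $7n$ groups can be exceptional at one point. So the span fills $S^2T^*$ if $C_1$ is large. QED.

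\medskip
Put $E=(C_1+10)n$ and $N_1=s_m-E$.

\st{4.C. Flat Quadratic Lemma.} {\sf Fix $D$ and let $n$ be large. There is a nonempty open set of homogeneous quadratic maps $\Psi':\R^m\to\R^{N_1}$ with the following properties.

(i) For some invertible matrix $\Gamma$, the map $\Psi=\Gamma\Psi'$ satisfies $d\Psi\cdot d\Psi=\nabla^sV^0$ for a cubic $1$-form $V^0$.

(ii) Every symmetric tensor with polynomial coefficients of degree $\le D$ has the form $\nabla^sV+2\,d\Psi\cdot d\chi$ with polynomial $V$ and $\chi$, which can be chosen to depend linearly on it.}

\pf By [E 1959], there is a graph on $\lfloor m/3\rfloor$ vertices with $E$ edges and girth $>D+2$. Place three disjoint copies of it on the set $\{1,\dots,m\}$. For an edge $a$ of the original graph let $c_a=\sum\xi_i\xi_j$, summed over the three copies $ij$ of $a$. Let $\mathcal W\subset S^2\R^{m*}$ be the annihilator of the $c_a$. It has dimension $N_1$, and it is spanned by squares: the $y_i^2$, the $(y_i+y_j)^2$ for non-edges $ij$, and the $(y_i+y_j+y_h-y_l)^2$ for two copies $ij$, $hl$ of one edge. Let the components of $\Psi^*$ be a basis of such squares. We show that a neighbourhood of $\Psi^*$ works.

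(ii) Modulo $\nabla^s$, the term $d\Psi\cdot d\chi$ equals $-\chi\cdot\nabla^2\Psi$. Surjectivity in bounded degree is an open condition, so it suffices to treat $\mathcal W$. Since $\mathcal W$ contains all non-edge monomials, it is enough to solve $\partial_iV_j+\partial_jV_i=h_{ij}$ for the edges $ij$. A cokernel element of degree $\le D$ is a family of polynomials $c_{ij}(\xi)$, indexed by the edges, with $\sum_jc_{ij}\xi_j=0$ for each $i$. Then $t_{ij}=\xi_i\xi_jc_{ij}$ satisfy $\sum_jt_{ij}=0$. A given monomial involves at most $D+2$ variables, so the edges on which it occurs form a forest. Looking at a leaf shows that this forest is empty.

(i) If $\sum_\alpha\nabla^2\Psi_\alpha\otimes\nabla^2\Psi_\alpha$ is totally symmetric, then $d\Psi\cdot d\Psi$ is the Hessian of a quartic. This holds for $\Psi^*$. By the implicit function theorem it is enough to prove that the map $S^2\mathcal W\to S^2(S^2)/S^4$ is onto. Dually, we must show that $\sum c_ah_a=0$, for quadrics $h_a$, forces $\sum c_a\odot h_a=0$.

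Fix $a$ and a monomial $\xi_h\xi_l$. Choose a copy $ij$ of $a$ in a copy of the graph containing neither $h$ nor $l$, and look at the coefficient of $\xi_i\xi_j\xi_h\xi_l$. If $hl$ is not an edge, then $\xi_h\xi_l$ does not occur in $h_a$. If $hl$ is a copy of $a'$, its coefficient in $h_a$ is minus that of $\xi_i\xi_j$ in $h_{a'}$. The same $ij$ can be used for any two copies of $a'$. Hence $h_a=\sum t_{aa'}c_{a'}$ with $t$ antisymmetric, as required. QED.

\section{Flat Models}

Let $\mathcal P=X\times\T^k$. Its {\it leaves} are the maps
$$T_xX\ni z\mapsto(x,\theta+d\phi_x(z)).$$
In this section all derivatives are taken along the leaves. Thus functions of $x$ are constants, and $d\theta_j=d\phi_j$.

\st{5.A. Auxiliary Coordinates.} Choose open sets $O'_\iota\supset\overline{O_\iota}$, again with at most two closures through any point. For a circle $j$, let $\epsilon_j\ge0$ be a smooth function on $X$ which is positive exactly on $O_j$. Let $\zeta_j:X\to[0,1]$ vanish exactly on $\overline{O_j}$ and equal one off $O_j'$. Define $\ell=(\ell',\ell''):\mathcal P\to\R^m$ by
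$$\ell'=\sum_{basic}\zeta_j\gamma_j(\theta_j),\qquad \ell''=\sum_jb_j\zeta_je^{i\theta_j}\mathbf v_j\in\C^{m''/2}.$$
Here any $m''/2$ of the vectors $\mathbf v_j$ are independent. In the first $B+3$ groups $b_j=1$. In any other group, the function $b_j(x)$ equals one on the sets $\overline{O_{j'}}$ of that group and is supported in the union of the corresponding $O'_{j'}$.

Near any $x$, at most $m''/2$ terms of $\ell''$ are nonzero. So wherever $b_j\zeta_j\ne0$, the function $e^{i\theta_j}$ is locally a linear function of $\ell''$, with coefficients smooth in $x$. Also $d\phi_j=-ie^{-i\theta_j}de^{i\theta_j}$, and any $d$ circle forms of a group span it. This gives the first of the following two facts.

$\bullet_{pol}$ Near a point of $\overline{O_j}$, the form $d\phi_j$ is the pullback by $\ell$ of a $1$-form with linear coefficients.

$\bullet_{Hess}$ The Hessian $\nabla^2\ell$ is a combination of the $d\phi_j^2$, whose $j$-th coefficient vanishes on $O_j$.

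\st{5.B. The Model Operator.} Let $\nu$ be a Euclidean bundle over $X$ with $TX\oplus\nu$ trivial of rank $s_n$. Its rank is much larger than $n$, so $\nu=\C^k\oplus\nu'$, where $\nu'$ contains one trivial summand $\R^{N_0}$ for each block.

Put $\mathcal F=\R^k\oplus\nu'$ and write its sections as $\psi=(u,\psi')$. The rank of $\mathcal F$ is $N_1+9n+O(1)$. So there is an orthogonal splitting $\mathcal F=\mathcal F_1\oplus\mathcal F_2$, with $\mathcal F_1$ trivial of rank $N_1$, such that $\mathcal F_2$ contains the block summands and contains the $j$-th vector of $\R^k$ over $O_j$. To get it, take a generic bundle map from $\R^{N_1}$ to the complement of the block summands, and multiply its $j$-th component by $\zeta_j$. The result is injective by general position.

For $v\in T^*$, $r\in\R^k$ and $\psi\in\mathcal F$, put
\begin{multline*}
\sV_1(v,r,\psi)=\nabla^sv+d\psi'\cdot d\psi'\\
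+\sum_j\Big[2r_jd\phi_j^2+(\epsilon_jdr_j-u_jd\phi_j)^2+(du_j+\epsilon_jr_jd\phi_j)^2\Big].
\end{multline*}
Its quadratic part is the metric induced by $\big(e^{i\theta_j}(\epsilon_jr_j+iu_j),\psi'\big)\in\nu$.

Let $\psi^0=\Psi\circ\ell\in\mathcal F_1$, with $\Psi$ from 4.C. The {\it model operator} acts on $U=(v,r,\psi_1,\psi_2)$, where $\psi_i\in\mathcal F_i$, by
$$\sV(U)=2\,d\psi^0\cdot d\psi_1+\sV_1(v,r,\psi_2).$$
It has the form (\ref{op}) on each leaf, and $U$ has $s_n$ components.

\st{5.C. Solutions.} Let $\theta^b\in\T^{m_0}$ be the integer combinations of the $\theta_j$ given by the block forms of group $b$. Let $\chi_b(x)$ vanish near the sets $\overline{O_j}$ of this group and equal one off the sets $O_j'$. Let $\epsilon_b(x)\ge0$ be positive exactly on the union of these $O_j'$ and of $O_b$. The block is {\it exact} at $x$ if $\epsilon_b(x)=0$.

Let $\mathcal N_x$ be the space of {\it free directions}. It consists of the directions $r_j$ with $\epsilon_j(x)>0$, together with the orthogonal complement in $\mathcal F_2$ of the summands of the exact blocks. Using $\epsilon_j$ and $\epsilon_b$ as factors, choose finitely many smooth sections $n_i(x)$ that span $\mathcal N_x$ at every $x$. Put
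$$(r^\circ,\psi_2)=\sum_b\chi_b\Theta(\theta^b)+\sum_in_i\,p_i(\ell),$$
where $p=(p_i)$ is an arbitrary family of polynomials of degree $\le2$.

By 5.A, near any point of $X$ the tensor $\sV_1(0,r^\circ,\psi_2)$ is the sum of two terms. One is the pullback by $\ell$ of a polynomial tensor of degree $\le D$, where $D$ does not depend on $n$. The other is a combination of those $d\phi_j^2$ for which $\epsilon_j$ vanishes near the point. This is the $D$ we use in 4.C.

Cancel the first term by 4.C(ii), taking $v=\ell^*V$ and $\psi_1=\chi\circ\ell$. We have
$$\nabla^s(\ell^*V)=\ell^*\nabla^sV+V\cdot\nabla^2\ell.$$
By $\bullet_{Hess}$, everything that remains is cancelled by adding to $r^\circ$ a term $r'$ with $\epsilon_jr_j'=0$. The equation is affine in $(v,r',\psi_1)$, so these local solutions can be patched by a partition of unity on $X$. We obtain smooth sections $U^p$ over $\mathcal P$, depending smoothly on $p$, with
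$$\sV(U^p)=0.$$
In the same way, 4.C(i) gives $v^0$ and $r^0$, with $\epsilon_jr_j^0=0$, such that
\begin{equation}\label{flat}
\nabla^sv^0+2\sum r_j^0d\phi_j^2+d\psi^0\cdot d\psi^0=0.
\end{equation}

\st{5.D. Model Theorem.} {\sf One can choose $\gamma$, $\Psi'$ and $p_0$ so that

(a) for almost every $p$, including $p_0$, the operator $\sV$ is good at $U^p$ wherever it is regular;

(b) for each leaf, $\sV$ is regular at $U^p$ on the whole leaf for almost every $p$;

(c) the set $Z\subset\mathcal P$ where $\sV$ is not regular at $U^{p_0}$ meets every bounded part of a leaf in a finite set.}

\pf We vary $\gamma$ only slightly, so that 4.B(iv) persists.

At a point of $\mathcal P$, let $W_f$ be spanned by the $d\phi_j^2$ with $\epsilon_j=0$ and by the Hessians of the exact blocks. These tensors are independent by 4.B(i). Linearize $\sV$ at $U^p$. The map $\alpha$ is onto, and $W$ is the sum of $W_f$ and the image of a linear map
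$$\mathsf A:\R^{N_1}\oplus\mathcal N_x\to S^2T^*/W_f.$$
The target has dimension $n$ more than the source, and regularity means that $\mathsf A$ is injective.

To describe $\mathsf A$, pair a direction $w$ with $\Psi'$ and with $\sum n_ip_i$, weighting the direction $r_j$ by $\epsilon_j^2$. This gives a polynomial on $\R^m$, with quadratic part $Q_w$. Then
\begin{equation}\label{A}
\mathsf Aw=-2\,\nabla^2(Q_w\circ\ell)+\dots\pmod{W_f}.
\end{equation}
The omitted terms are of two kinds. Some come from the blocks that are not exact, and do not depend on $\gamma,\Psi',p$. The others are multiples of $d\phi_j^2$, $d\phi_j\odot dr_j$ and $d\phi_j\odot du_j$, for the at most two $j$ with $\epsilon_j>0$. They depend on the parameters only through the corresponding functions $r_j$ and $u_j$. We call these at most four directions {\it special}.

By $\bullet_{Hess}$, the first term of (\ref{A}) is $-4\,(d\ell)^*Q_w$ modulo $W_f$. Vary the $p_i$ without changing their $1$-jets at the given value of $\ell$. Then 4.B(iv) shows that $\mathsf A$ is a surjective affine function of $(\Psi',p)$. Its restriction to $\R^{N_1}$ depends only on $\Psi'$, and its restriction to $\mathcal N_x$ is a surjective function of $p$.

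Locally, all these data depend on fewer than $7n$ coordinates of $\mathcal P$: the point $x$, the basic angles, and boundedly many other angles. We apply 1.E separately on each subset of $X$ where a given collection of the $\epsilon_j,\epsilon_b$ vanishes.

\smallskip
{\it Proof of} (a). At least $B+1$ blocks are exact, and by 4.B(ii) some $B$ of them have independent differentials. The field $W$ contains their good fields along the whole leaf. By 4.B(ii), the hypothesis of 2.F holds with our $e$. So the injective $\mathsf A$ for which no block is attached have codimension $\ge8n$, and generic parameters avoid them everywhere. By 2.E the field is good. For a witness of a block, $\beta^{-1}(\xi\odot\e)$ has a nonzero component in the summand of that block, on which $\cE$ is injective. So the operator is good.

\smallskip
{\it Proof of} (b). Since $\dim\mathcal N_x\ge8n$, for generic $\Psi'$ the map $\mathsf A$ is everywhere injective on $\R^{N_1}$. For such $\Psi'$, regularity at a given point fails in codimension $n+1$ in $p$. A leaf has dimension $n$.

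\smallskip
{\it Proof of} (c). The source of $\mathsf A$ has dimension at most $s_m-C_1n$. The forms of rank $<100$ on $\R^{m'}$ have codimension at least $s_m-(m''+100)n$. If $C_1$ is large, then for generic $(\Psi',p)$,
\begin{equation}\label{hundred}
\mathrm{rank}\,Q_w|_{\R^{m'}}\ge100\qquad\text{for all $x$ and all }w\ne0.
\end{equation}

Suppose that a small ball in a leaf contains infinitely many points $z_i\in Z$, and choose $w_i\neq0$ with $\mathsf A(z_i)w_i=0$. There are two cases.

First, suppose that $8n$ of the $w_i$ are independent modulo the special directions. Then the corresponding $Q_{w_i}$ can be varied independently, with the special functions fixed. So the equations $\mathsf A(z_i)w_i=0$ are independent conditions on $(\Psi',p)$. For each $i$, their number exceeds the number of unknowns in $(z_i,[w_i])$ by one. The total excess $8n$ is larger than the number of remaining variables. This case does not occur for generic parameters.

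Otherwise all $w_i$ lie in a subspace $\mathcal L$ of dimension $\le8n+4$. Pass to an infinite subset of the $z_i$ on which each basic $\theta_j$ is constant or injective. By 4.B(iii), fewer than $2n$ of them are constant. Hence the $d\phi_j$ with $\theta_j$ injective and $\zeta_j=1$ span $T^*$. By Hermite interpolation, varying $\gamma$ then changes $d\ell'$ arbitrarily and independently at $n^3$ of the points, while keeping the values of $\ell'$ there.

Apply 4.A to (\ref{A}), with $\mathcal S=W_f$, $\rho=100$ and $j=\lfloor n/4\rfloor$, using (\ref{hundred}). Each equation $\mathsf A(z_i)w_i=0$ imposes at least $12n$ conditions on $d\ell'(z_i)$. The pair $(z_i,w_i)$ has at most $9n+4$ unknowns. The total excess is at least $2n^4$, whereas $\mathcal L$ and the leaf depend on $O(n^3)$ relevant parameters. This case does not occur for generic $\gamma$.

By Fubini's theorem, (a), (b) and (c) can be achieved together. QED.

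\section{Compression}

Let $X_\lambda=(X,\lambda^2g)$, and map it to $\mathcal P$ by $x\mapsto(x,\lambda\phi(x))$. As $\lambda\to\infty$, these maps converge on bounded balls to the leaves. We use them to pull sections and coefficients back to $X_\lambda$.

We say that operators $\sD_i$ on $X_{\lambda_i}$, with $\lambda_i\to\infty$, {\it converge to} $\sV$ if the differences between their coefficients, including $h_0$, and those of $\sV$ tend to zero in $C^\infty$. In comparing the maps $\cE$, the bundle $\nu$ is placed in $\R^{s_n}$ by isometric injections whose derivatives tend to zero.

\st{6.A. Solvability Lemma.} {\sf If $\sD_i$ converge to $\sV$, then for large $i$ there are smooth $U_i$ with $\sD_i(U_i)=0$ and $U_i-U^{p_0}\to0$ in $C^\infty$.}

\pf The set $Z$ is compact. By 5.D(c), it contains no nontrivial continuum lying in a leaf. A Hausdorff limit of continua is a continuum. So $Z$ has a neighbourhood $\mathcal O$ such that, for large $i$, all components of the preimage of $\mathcal O$ in $X_{\lambda_i}$ have diameter at most one. Fix cutoffs $\chi,\chi'$ on $\mathcal P$ such that $\chi$ is supported in $\mathcal O$, $\chi=1$ near the support of $\chi'$, and $\chi'=1$ near $Z$.

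Fix $\eta>0$. By 5.D(a), 5.D(b) and compactness, there are finitely many $p$ with $|p-p_0|<\eta$ such that, on every ball of radius two in a leaf, $\sV$ is good at one of these $U^p$. The jets that occur lie in a compact set of good jets, which depends on $\eta$. On each component of the preimage of $\mathcal O$ choose such a $p$, and replace $U^{p_0}$ there by
$$U^{p_0}+\chi\,(U^p-U^{p_0}).$$
Call the resulting section $U$. In every $C^j$-norm, $\sD_i(U)=O(\eta)+o(1)$. Near the support of $\chi'$ it is $o(1)$, because there $U=U^p$.

Apply 3.A to the operators recentred at $U$, with $h_i=-\chi'\sD_i(U)$. After this correction, which tends to zero, the error is $(1-\chi')\sD_i(U)$.

Now let $\eta\to0$ sufficiently slowly with $i$. The corrected sections converge to $U^{p_0}$ and the errors converge to zero. The errors are supported outside a fixed neighbourhood of $Z$, where $\sV$ is good at $U^{p_0}$ with jets in a fixed compact set. A second application of 3.A removes them. QED.

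\st{6.B. The Isometric Equation Converges to $\sV$.} We use three small parameters $t_1,t_2,t_3$. Let $F:X\to\R^{s_n}$ be a smooth immersion. Its normal bundle is isomorphic to $\nu$, since the rank exceeds $n$; choose an isometry $\jmath$ between them. For a $1$-form $v$ and a section $w$ of $\nu$ over $X_\lambda$, put
\begin{equation}\label{f}
f=F+\lambda^{-1}\big(t_1\,\jmath w+\tfrac12t_1^2\,dF(v^\sharp)\big),
\end{equation}
where $\sharp$ refers to the metric induced by $F$. The metric defect of $\lambda f$ on $X_\lambda$, divided by $t_1^2$, is an operator of the form (\ref{op}) in $(v,w)$. As $\lambda\to\infty$ it approaches
\begin{equation}\label{vk}
t_1^{-2}(dF\cdot dF-g)+\nabla^sv+dw\cdot dw+O(t_1^2).
\end{equation}

Put $R_j=(\epsilon_j+t_2)^{-1}$, and substitute
$$w=\Big(e^{i\theta_j}\big(R_j+r_j/R_j+iu_j\big),\ \psi'\Big),\qquad v\mapsto v-2\sum R_ju_j\,d\phi_j.$$
A direct expansion turns $\nabla^sv+dw\cdot dw$ into $\sum R_j^2d\phi_j^2+\sV_1(v,r,\psi)$, with $\epsilon_j+t_2$ in place of $\epsilon_j$. The first sum depends only on $x$. It is cancelled in (\ref{vk}), to any required accuracy, if $dF\cdot dF$ is $C^0$-close to
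$$g'=g-t_1^2\sum R_j^2d\phi_j^2.$$
Thus $\sV_1$ is a limit of our operators.

Next substitute in $\sV_1$
$$\psi=t_3^{-1}\psi^0+t_3\psi_1+\psi_2,\qquad v\mapsto v+t_3^{-2}v^0,$$
$$r_j\mapsto r_j+t_3^{-2}\big(r_j^0-\tfrac12(u_j^0)^2\big)-t_3^{-1}u_j^0u_{j,2}-u_j^0u_{j,1}.$$
Here $u_j^0,u_{j,1},u_{j,2}$ are the $j$-th components of $\psi^0,\psi_1,\psi_2$. This substitution is affine. The shift of $r_j$ vanishes on $O_j$, and so do $u_j^0$ and $u_{j,1}$. By (\ref{flat}) and the orthogonality of $\mathcal F_1$ and $\mathcal F_2$, the result is $\sV+O(t_3)$.

Choose in turn $t_3$, $t_2$, $t_1$, the accuracy of $F$ and $\lambda^{-1}$, each sufficiently small in terms of the previous choices. Then the equation $df\cdot df=g$ becomes $\sD_i(U)=0$, with $\sD_i$ converging to $\sV$.

\st{6.C. Proof of 1.A.} (a) For small $t_1$, the map $f_0$ is strictly short for $g'$. By the $C^1$ theorem [N 1954] and smoothing, there is a smooth embedding $F$ within $\delta/2$ of $f_0$ whose metric is as $C^0$-close to $g'$ as we wish. By 6.A and 6.B, formula (\ref{f}) gives a smooth isometric map $f$.

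We have $|df-dF|=O(t_1)$ and $|f-F|=O(1/\lambda)$, where the constants depend on $t_2$ and $t_3$. Take $t_1$ small. Then $f$ is injective on balls whose radius depends only on $F$. For large $\lambda$ it is therefore an embedding, within $\delta$ of $f_0$.

\smallskip
(b) Take a smooth injective bundle map $TX\to\R^{s_n}$ close to $df_0$, and orthonormal vector fields $e_j,e_j'$, $1\le j\le2n+1$, normal to its image. By [N 1954] there is a smooth map $\varphi:X\to\R^{2n+1}$ whose metric is close to $g'-df_0\cdot df_0$. Put
$$F_\delta=f_0+\delta\sum_j\big(e_j\cos(\varphi_j/\delta)+e_j'\sin(\varphi_j/\delta)\big).$$
For small $\delta$, its metric is close to $g'$.

The differential $dF_\delta$ is a smooth function of $(x,\varphi/\delta,\delta)\in X\times\T^{2n+1}\times[0,\delta_0]$. The dimension of this space is less than the rank of $\nu$, so $\jmath$ can be chosen as a smooth function on it too. Hence the $j$-th derivatives of $dF_\delta$ and $\jmath$ are $O(\delta^{-j})$.

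It follows that for each $i$ we can fix $t_1,t_2,t_3$, the data above, and numbers $L_i\ge i$ and $\delta_i$, with the following property. For all $\delta\le\delta_i$, the operator built from $F_\delta$ with $\lambda=L_i/\delta$ is within $1/i$ of $\sV$ in $C^i$. By 6.A there is a single $i$ for which the equation has, for all these $\delta$, a solution with $\|U-U^{p_0}\|_2\le1$. Otherwise we could choose a failing $\delta$ for each $i$ and contradict 6.A.

For this $i$, formula (\ref{f}) gives isometric immersions with
$$|f-f_0|\le C\delta,\qquad |\nabla^2f|\le C/\delta.$$
Replacing $\delta$ by a fixed small multiple of itself completes the proof. QED.

\section{Perspective and Problems}

\st{7.A. Small Dimensions.} Our $n_0$ is very large, mainly because of the graph of large girth in 4.C. Some restriction is necessary, since the theorem fails for $n=2$. Gaussian covectors need $n\ge5$. Does 1.A hold for all $n\ge5$?

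\st{7.B. Curvature.} The constant in 1.A(b) comes from compactness arguments and depends on $(X,g,f_0)$. It remains open whether it can be bounded by a universal constant, as conjectured in [Gr 2022] for $N\ge s_n+1$.

\st{7.C. Other Categories.} We have not treated non-compact manifolds or curved targets. The construction also says nothing about analytic embeddings, since its corrections have compact support. Does every closed analytic Riemannian manifold of large dimension embed analytically and isometrically in $\R^{s_n}$?

\section{References}
\begingroup\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[B-G-Y 1983] R. Bryant, P. Griffiths, D. Yang, {\sl Characteristics and existence of isometric embeddings}, Duke Math. J. 50, 893--994.

[C 1927] \'E. Cartan, {\sl Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. 6, 1--7.

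[E 1959] P. Erd\H os, {\sl Graph theory and probability}, Canad. J. Math. 11, 34--38.

[Gr 1986] M. Gromov, {\sl Partial Differential Relations}, Springer.

[Gr 2022] M. Gromov, {\sl Isometric immersions with controlled curvatures}, arXiv:2212.06122.

[G-R 1970] M. Gromov, V. Rokhlin, {\sl Embeddings and immersions in Riemannian geometry}, Uspekhi Mat. Nauk 25:5, 3--62.

[G\"u 1990] M. G\"unther, {\sl Isometric embeddings of Riemannian manifolds}, Proc. ICM Kyoto, 1137--1143.

[H-K 2012] Q. Han, M. Khuri, {\sl The linearized system for isometric embeddings and its characteristic variety}, Adv. Math. 230, 263--293.

[H 1960] L. H\"ormander, {\sl Differential equations without solutions}, Math. Ann. 140, 169--173.

[J 1926] M. Janet, {\sl Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. 5, 38--43.

[L 2026] Z. Long, {\sl Smooth local isometric embeddings in dimension four}, arXiv:2611.10598.

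[N 1954] J. Nash, {\sl $C^1$ isometric imbeddings}, Ann. of Math. 60, 383--396.

[N 1956] J. Nash, {\sl The imbedding problem for Riemannian manifolds}, Ann. of Math. 63, 20--63.

[OA 2026a] OpenAI, {\sl Smooth isometric immersions of closed surfaces into Euclidean four-space}, preprint, github.com/openai/math.

[OA 2026b] OpenAI, {\sl A smooth metric with no local isometric immersion into three-space}, preprint, github.com/openai/math.

[W 1984] W. Waterhouse, {\sl The codimension of singular matrix pairs}, Linear Algebra Appl. 57, 227--245.

[Y-W 2026] W. Yang, Y. Wang, {\sl Smooth local isometric and conformal embeddings in optimal dimension}, preprint, hexagon:2610.00378.
\endgroup

\end{document}
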